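\documentclass[a4paper,10pt,parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\defs}{\coloneqq}
\newcommand{\dr}{\,\mathrm dr}
\newcommand{\dw}{\,\mathrm dw}
\newcommand{\tmax}{T_{\max}}
\newcommand{\Ombar}{\overline\Omega}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setkomafont{title}{\normalfont\Large}
\title{Collapse into a Dirac mass in higher-dimensional fully parabolic Keller--Segel systems}
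\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We describe singularities of the fully parabolic Keller--Segel system
\begin{equation}\tag{$\star$}
 u_t=\nabla\cdot\big((u+1)^{m-1}\nabla u-u(u+1)^{q-1}\nabla v\big),\qquad v_t=\Delta v-v+u
\end{equation}
in a ball of $\R^n$, $n\ge3$. The known blow-up proofs argue by contradiction and do not tell whether mass concentrates. We show that an open set of radial initial data leads to a Dirac mass at a finite blow-up time $T$, for the classical choice $m=q=1$ and more generally whenever
\[
 -1<m-q<\frac{n-2}{n}\quad\text{and}\quad(1-q)\alpha<n-2,\qquad\text{where }\alpha=\frac{2(n-1)}{m-q+1}.
\]
The mass, which may be arbitrarily small, travels on a thin shell of radius $(a+o(1))\sqrt{T-t}$, where $a$ is explicit and depends only on $n$. This differs from the law for the parabolic--elliptic system. We also prove that all radial solutions satisfy $u\le C|x|^{-\alpha}$ up to a logarithm. By the collapsing solutions, this exponent is optimal. The proof treats $(\star)$ as a phase-field approximation of a supercooled Stefan problem.\\[2pt]
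\textbf{AMS Classification (2020):} 35B44 (primary); 35B40, 35K59, 35R35, 92C17 (secondary)
\end{abstract}

\section{Introduction}
Cells of density $u$ which secrete a chemical of concentration $v$ and climb its gradient are modelled by the Keller--Segel system
\begin{equation}\label{KS}
 \begin{cases}
 u_t=\nabla\cdot(\phi(u)\nabla u-\psi(u)\nabla v)&\text{in }\Omega\times(0,T),\\
 v_t=\Delta v-v+u&\text{in }\Omega\times(0,T),\\
 \partial_\nu u=\partial_\nu v=0&\text{on }\partial\Omega\times(0,T),\\
 u(\cdot,0)=u_0,\ v(\cdot,0)=v_0&\text{in }\Omega.
 \end{cases}
\end{equation}
We always take $\Omega=B_R(0)\subset\R^n$, $\phi(s)=(s+1)^{m-1}$ and $\psi(s)=s(s+1)^{q-1}$. The classical model \cite{KS} has $m=q=1$, and other exponents describe volume filling \cite{PH}. It was proposed early on (\cite{Na}, \cite{CP}) that aggregation should appear as \emph{chemotactic collapse}, that is, as convergence of $u$ in finite time to a measure with an atom.

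Much is known about the occurrence of blow-up for $n\ge2$. Solutions stay bounded if $m-q>\frac{n-2}{n}$ (\cite{TW}). In the supercritical range $m-q<\frac{n-2}n$ there are unbounded solutions (\cite{Wi10}), which are global if $q\le0$ (\cite{Wi19}). Within that range, finite-time blow-up was proved by Winkler \cite{Wi13} for $m=q=1$ (see \cite{LinZ} for a recent criterion), by Cie\'slak and Stinner for $\max\{m,q\}\ge1$ (see \cite{CS12}, \cite{CS15}), and by Cao and Fuest \cite{CF} for certain exponents with $\max\{m,q\}<1$. These proofs refute global existence and leave the nature of the singularity open.

For the classical model in the plane, collapse does occur (\cite{HV}, \cite{NSS}). For $n\ge3$, singularities have been described for its parabolic--elliptic simplification. There one finds radially decreasing solutions with profiles of order $|x|^{-2}$, hence without an atom (\cite{SW}, \cite{GS}). One also finds collapse of a mass $M$ along a shell whose radius is of order $(M(T-t))^{1/n}$. This was predicted in \cite{HMV} (see also \cite{BCKSV}) and proved, together with radial stability, by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}, whose theorem is the closest precedent of ours. Dirac masses that may form after blow-up are studied in \cite{Fl}. In the radial setting the simplified system reduces to a scalar equation, which is not the case for \eqref{KS}.

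For radial solutions of \eqref{KS} itself, Winkler \cite{Wi20} and Fuest \cite{Fu20} obtained the bounds
\begin{equation}\label{old}
 u(x,t)\le C|x|^{-\alpha'}\qquad\text{for }\alpha'>\frac{n(n-1)}{n(m-q)+1},\quad\text{if }-\frac1n<m-q\le\frac{n-2}n\text{ and }m>\frac{n-2}{n}.
\end{equation}
They are the main tool in \cite{CF}, and their optimality is listed as unknown in \cite{Fu22}. We are not aware of a result in the literature which decides whether \eqref{KS} with $n\ge3$ and supercritical exponents admits collapse, even for $m=q=1$.

\paragraph{Main results.}
We answer both questions for a range of exponents containing $m=q=1$. Put
\[
 k\defs m-q+1,\qquad\alpha\defs\frac{2(n-1)}{k},\qquad\ell(r)\defs\ln\Big(e+\frac1r\Big),\qquad\omega_n\defs|\partial B_1(0)|,
\]
and for $n\ge3$ let $a>0$ be the unique solution of
\begin{equation}\label{defa}
 (n-2)\int_0^1\xi^{n-3}e^{a^2(\xi^2-1)/4}\,\mathrm d\xi=\frac12
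\end{equation}
(so $a\approx2.13$ if $n=3$). A pair of functions is called \emph{admissible} if both belong to $C^\infty(\Ombar)$, are nonnegative and radially symmetric, and have vanishing normal derivative on $\partial\Omega$.

\begin{theorem}\label{th:main}
Let $n\ge3$ and $R>0$, and suppose that
\begin{equation}\label{range}
 -1<m-q<\frac{n-2}n\qquad\text{and}\qquad(1-q)\alpha<n-2.
\end{equation}
For all $M_0,A>0$ and $\sigma\in(0,1)$ there are $\eps_0,C>0$ and admissible pairs $(U_\eps,V_\eps)_{\eps\in(0,\eps_0)}$ with $\int_\Omega U_\eps=\omega_nM_0$ and the following property. Let $\eps\in(0,\eps_0)$ and let $(\tilde u,\tilde v)$ be admissible with $\tilde u>0$ in $\Ombar$ and $\|\tilde u\|_{C^1(\Ombar)}+\|\tilde v\|_{C^2(\Ombar)}\le A$. Then the solution of \eqref{KS} with $(u_0,v_0)=(U_\eps+\tilde u,V_\eps+\tilde v)$ blows up at a finite time $T$, and there is $M_*>0$ with $|M_*-M_0|\le C\eps$ such that, as $t\nearrow T$:
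\begin{enumerate}
\item $u(\cdot,t)\to\omega_nM_*\delta_0+u_T$ weakly in the sense of measures, where $0\le u_T(x)\le C|x|^{-\sigma}$.
\item For every $\eta>0$, the integral of $u(\cdot,t)$ over $\big\{\big||x|-a\sqrt{T-t}\big|<\eta\sqrt{T-t}\big\}$ tends to $\omega_nM_*$.
\item $v(\cdot,t)\to v_T$ locally uniformly in $\Ombar\setminus\{0\}$, and $|x|^{n-2}v_T(x)\to\frac{M_*}{2(n-2)}$ as $x\to0$.
\item $\|u(\cdot,t)\|_{L^\infty(\Omega)}\le C(T-t)^{-\alpha/2}\ell(T-t)^{1/k}$. Moreover, there are $t_j\to T$ with $\frac{T-t_{j+1}}{T-t_j}\to1$ and
\[
 (T-t_j)^{\alpha/2}\|u(\cdot,t_j)\|_{L^\infty(\Omega)}\to a^{-\alpha}\Big(\frac{kM_*^2}{8}\Big)^{1/k},
\]
and $\limsup_{(x,t)\to(0,T)}|x|^\alpha u(x,t)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:pw}
Let $n\ge2$, $R,A>0$ and $-1<m-q<\frac{n-2}n$. There is $C>0$ such that for all admissible data with $\int_\Omega u_0\le A$, $u_0\le A|x|^{-\alpha}$ and $|\nabla v_0|\le A|x|^{1-n}$, the solution of \eqref{KS} satisfies
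\[
 u(x,t)\le C|x|^{-\alpha}\ell(|x|)^{1/k}\qquad\text{and}\qquad|\nabla v(x,t)|\le C|x|^{1-n}\ell(|x|)
\]
as long as it exists.
\end{theorem}

\begin{remark}
Condition \eqref{range} holds for $m=q=1$ in every dimension $n\ge3$. In that case $\alpha=2(n-1)$ replaces the exponent $n(n-1)$ of \eqref{old}, and the rate in (iv) is $(T-t)^{-(n-1)}$. In general, $\alpha$ is smaller than the threshold in \eqref{old}, and by (iv) it cannot be lowered when \eqref{range} holds. We do not know whether the logarithms can be removed, or whether the limit in (iv) holds along all sequences.

In contrast to \cite{CGMN}, the radius in (ii) is independent of the mass. It is also independent of $m$ and $q$. By (iii), the final signal is asymptotically only one half of the Newtonian potential of the collapsed mass.
\end{remark}

\begin{remark}
For fixed $\eps$, the data in Theorem~\ref{th:main} contain a set of admissible pairs which is open in $C^1\times C^2$, so the collapse is stable under radial perturbations. Nonradial perturbations are not considered. The total mass is arbitrary, and the collapsing fraction can be arbitrarily close to $1$. Formula \eqref{data} below gives $\|U_\eps\|_{L^1}+\|V_\eps\|_{W^{1,1}}\le C(n,R)M_0$. Hence the data leading to collapse are dense among all admissible pairs with respect to $L^1\times W^{1,1}$.
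\end{remark}

\paragraph{Key new idea: A hidden Stefan problem.}
Let $w$ be the mass function of $u$ (as in \cite{JL}) and let $\Th=w+r^{n-1}v_r$. Up to a lower-order term, $\Th$ solves a heat equation with source $w_t$, and the energy contains the double-well potential $w(M-w)$. This is the structure of a phase-field model \cite{Ca} with temperature $\Th$ and latent heat $M$. A shell of mass $\omega_nM$ is an interface between the phases $w=0$ and $w=M$, and the forces on it balance if $\Th=\frac M2$ there. The resulting supercooled Stefan problem has only one ancient solution in the relevant class.

We do not linearize around this solution. A hole-filling argument in the spirit of \cite{Wid}, but with sharp constant, shows that the shell stays thin. Barriers prevent an earlier blow-up at the centre and limit the inflow from outside. Compactness then forces the solution to follow the ancient solution at all scales.

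\paragraph{Plan of the paper.}
Section~\ref{s:var} introduces the new variables and solves the limit problem. Section~\ref{s:data} defines the initial data and a trapping regime. We study this regime away from the shell in Section~\ref{s:away} and near it in Section~\ref{s:thin}, and prove Theorem~\ref{th:main} in Section~\ref{s:end}. Appendix~\ref{s:pw}, which uses only the beginning of Section~\ref{s:var}, proves Theorem~\ref{th:pw} and three auxiliary estimates.

\section{The functions $w$, $p$ and $\Th$}\label{s:var}
For admissible data, \eqref{KS} has a unique maximal classical solution. It is radial and nonnegative, belongs to $C^{2,1}(\Ombar\times[0,\tmax))$ and is smooth for $t>0$. If $u_0>0$ in $\Ombar$ then $u>0$, and if $\tmax<\infty$ then $u$ is unbounded (see \cite{Am} and \cite[Lemma~4.1]{CF}). Moreover, $\int_\Omega u$ is constant and $\int_\Omega v\le\max\{\int_\Omega u_0,\int_\Omega v_0\}$. With $r=|x|$ we set
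\[
 w\defs\int_0^r\rho^{n-1}u(\rho,t)\,\mathrm d\rho,\quad p\defs r^{n-1}v_r,\quad\Th\defs w+p,\quad J\defs\phi(u)u_r-\psi(u)v_r,\quad L\defs\partial_r^2-\frac{n-1}r\partial_r.
\]
Then
\begin{equation}\label{sys}
 w_t=r^{n-1}J,\qquad p_t=L\Th-p,\qquad\Th_r=r^{n-1}(v_t+v).
\end{equation}
We write $\langle g_1,g_2\rangle\defs\int_0^Rr^{n-1}g_1g_2\dr$, denote the associated norm by $\|\cdot\|$, and let
\[
 \Phi(s)\defs\int_0^s\phi,\qquad G(s)\defs\int_1^s\!\!\int_1^{\xi}\frac\phi\psi\,\mathrm d\xi\ge0,\qquad H(s)\defs\int_0^s\frac{\xi\phi(\xi)}{\psi(\xi)}\,\mathrm d\xi=\frac{(1+s)^k-1}k.
\]
If $u_0>0$, the energy
\begin{align}
 \F&\defs\tfrac12\|v_r\|^2+\tfrac12\|v\|^2-\langle u,v\rangle+\langle G(u),1\rangle\notag\\
 &=\frac12\int_0^Rr^{1-n}(\Th^2-w^2)\dr-w(R)v(R)+\tfrac12\|v\|^2+\langle G(u),1\rangle\label{energy}
\end{align}
satisfies $\F'=-\D$, where $\D\defs\|v_t\|^2+\|J/\sqrt{\psi(u)}\|^2$ (\cite[Lemma~2.1]{Wi10}).

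Now let $n\ge3$. For $b\in\R$, let $f_b(y)$ be the multiple of $\int_0^y\xi^{n-1}e^{b\xi^2/2}\,\mathrm d\xi$ with $f_b(1)=1$. For every positive $C^1$ function $\la(t)$,
\begin{equation}\label{fb}
 (\partial_t-L)f_b\Big(\frac r\la\Big)=(-\la\la'-b)\frac r{\la^3}f_b'\Big(\frac r\la\Big).
\end{equation}
An integration by parts gives
\begin{equation}\label{Ib}
 \frac b{f_b'(1)}=1-(n-2)\int_0^1\xi^{n-3}e^{b(\xi^2-1)/2}\,\mathrm d\xi.
\end{equation}
This is strictly increasing in $b$, and by \eqref{defa} it equals $\frac12$ at $b_*\defs a^2/2$. We put $f\defs f_{b_*}$ and
\[
 \Th_*\defs\tfrac12\min\{f,1\},\qquad P_*\defs\Th_*-\one_{\{y>1\}},\qquad F_*\defs\frac12\int_0^\infty y^{1-n}\big(\Th_*^2-\one_{\{y>1\}}\big)\,\mathrm dy.
\]
If $(\la^2)'=-a^2$, then $\Th=M\Th_*(r/\la)$ solves the Stefan problem
\begin{equation}\label{stefan}
 \partial_t\big(\Th-M\one_{\{r>\la(t)\}}\big)=L\Th,\qquad\Th(0,t)=0,\qquad\Th(\la(t),t)=\frac M2,
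\end{equation}
where the equation holds in the sense of distributions in $\{r>0\}$. The converse is also true.

\begin{lemma}\label{l:liou}
Let $M,c,C>0$. Let $\la\colon(-\infty,0]\to(0,\infty)$ be continuous with $\la(0)=1$ and
\begin{equation}\label{holder}
 |\la(t)-\la(t')|\le C\la(t)^{-1/2}(t-t')^{3/4}\qquad\text{whenever }0\le t-t'\le c\la(t)^2.
\end{equation}
If $\Th$ is bounded and continuous on $[0,\infty)\times(-\infty,0]$ and solves \eqref{stefan}, then $\la(t)=\sqrt{1-a^2t}$ and $\Th=M\Th_*(r/\la)$.
\end{lemma}
\begin{proof}
In each of the regions $\{r<\la\}$ and $\{r>\la\}$, a bounded subsolution of $\partial_t-L$ which is continuous up to the lateral boundary and nonpositive there is nonpositive. To see this, subtract a small multiple of the strict supersolution $r^2-t$. In particular, $\theta\defs\Th-\frac M2$ vanishes for $r\ge\la$.

We use the following boundary regularity result (\cite[Theorem~2.1]{Wa} or \cite{LiZ}, combined with interior estimates). Let a bounded continuous function solve the heat equation with bounded right-hand side on one side of a curve which is H\"older continuous in time with exponent larger than $\frac12$, and let it vanish on the curve. Then its spatial derivative extends continuously to the curve and is locally bounded in terms of these data. This applies to $r^{(1-n)/2}\theta$. Thus $\theta_r$ is continuous up to the curve from the left, and $|\theta_r(\la^-,t)|\le C/\la$ by \eqref{holder} and scaling.

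For fixed $\rho<\la$, multiplying \eqref{stefan} by $r^{1-n}$ and integrating over $r>\rho$ gives, locally in time,
\[
 \frac{\mathrm d}{\mathrm dt}\int_\rho^\la r^{1-n}(\theta+M)\dr=-\rho^{1-n}\theta_r(\rho,t).
\]
Mollification provides smooth curves $\la_\eta$ with $0<\la-\la_\eta\le C\eta^{3/4}$ and $|\la_\eta'|\le C\eta^{-1/4}$, so that $\la_\eta'\theta(\la_\eta,t)\to0$ as $\eta\to0$. Integrating $r^{1-n}\theta_t=(r^{1-n}\theta_r)_r$ over $(\rho,\la_\eta)$ therefore yields $\frac{\mathrm d}{\mathrm dt}\int_\rho^\la r^{1-n}\theta\dr=[r^{1-n}\theta_r]_\rho^{\la^-}$. On subtracting, we find that $\la\in C^1$ and that
\[
 b(t)\defs-\la\la'=\frac\la M\theta_r(\la^-,t)
\]
is bounded. Let $\overline b\defs\sup b$. By \eqref{fb} and the maximum principle above, $\Th\ge\frac M2f_{\overline b}(r/\la)$ for $r\le\la$, with equality at $r=\la$. Comparing derivatives there gives $b(t)\le\frac12f_{\overline b}'(1)$ for all $t$, and so $\overline b\le b_*$ by \eqref{Ib}. In the same way $\inf b\ge b_*$. Hence $b\equiv b_*$, and the two comparisons identify $\Th$.
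\end{proof}

\section{Initial data leading to collapse}\label{s:data}
In Sections~\ref{s:data}--\ref{s:end} we fix $n,R,m,q,M_0,A,\sigma$ as in Theorem~\ref{th:main}. By \eqref{range} we have $0<k<2$, $\alpha>n$ and $\alpha q>2$. Consequently,
\[
 \alpha(k-1)<n-2,\qquad\alpha(m+1)=2n-2+\alpha q>2n,\qquad\alpha(1-k)<\alpha-n.
\]
We may thus choose $\vt\in(0,\frac14)$ with
\begin{equation}\label{vt}
\begin{gathered}
 nk(1+\vt)+\vt\le2n-2,\qquad(\alpha+\vt)(1-q)_++2n\vt\le n-2,\\
 (\alpha+\vt)\big((k-1)_++\vt\big)+\vt\le n-2,
\end{gathered}
\end{equation}
and then $\gamma\in(0,\frac\vt2)$ with
\begin{equation}\label{gamma}
 \beta\defs\alpha-\frac\gamma{2k}>\max\Big\{n,\frac{2n}{m+1}\Big\},\qquad N\defs\frac\beta{\beta+\frac\gamma4-n}\ge1,\qquad N(1-k)\le1.
\end{equation}
We also set $\kappa\defs\sigma/(n\max\{1,m,q\})$.

There are two small parameters: first $\delta>0$ is chosen small, and then $\eps_0$ is chosen small depending on $\delta$. All lemmas are understood in this sense. Positive constants $c,C$ and those in $O(\cdot)$ depend only on the quantities fixed above. In particular, they do not depend on $\delta,\eps,\tilde u,\tilde v$ or on time. Constants $c_\delta,C_\delta$ may also depend on $\delta$. Unless another limit is indicated, $o(1)$ tends to zero uniformly as $\eps\to0$ for fixed $\delta$.

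Let $\chi\in C^\infty(\R)$ be nondecreasing with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$, and put $\chi_\eps(r)\defs\chi((r-\eps)/\eps^{1+\vt})$. Let $\zeta\in C^\infty([0,R];[0,1])$ equal $1$ on $[0,\frac R2]$ and vanish near $R$. We define
\begin{equation}\label{data}
 U_\eps\defs M_0r^{1-n}\chi_\eps',\qquad V_\eps(r)\defs\frac{M_0}2\int_r^R\rho^{1-n}\Big(\chi_\eps\zeta-(1-\chi_\eps)f\Big(\frac\rho\eps\Big)\Big)\,\mathrm d\rho.
\end{equation}
From now on, $(u,v)$ is the solution considered in Theorem~\ref{th:main}.

\begin{lemma}\label{l:data}
The pair $(U_\eps,V_\eps)$ is admissible, and
\[
 u_0\le C(r+\eps)^{-n-\vt},\quad|u_{0r}|\le Cr^{-n-2},\quad v_0+(r+\eps)|v_{0r}|\le C(r+\eps)^{2-n},\quad\|v_t(\cdot,0)\|^2\le C\eps^{-n}.
\]
For $t=0$ and $r\le\frac R2$ we have
\begin{equation}\label{init}
 w=M_0\chi_\eps+O(r^n),\qquad\Th=\tfrac{M_0}2\big((1-\chi_\eps)f(r/\eps)+\chi_\eps\big)+O(r^n).
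\end{equation}
\end{lemma}
\begin{proof}
Since $y^{-n}f(y)$ is entire and even, $V_\eps$ is smooth. It is nonnegative for $r\ge\eps+\eps^{1+\vt}$. For smaller $r$, an integration by parts and $f'(1)=2b_*$ give
\[
 \frac2{M_0}\eps^{n-2}V_\eps\ge\frac1{n-2}-\int_0^1y^{1-n}f\,\mathrm dy-o(1)=\frac{2e^{-b_*/2}}{n-2}-o(1)>0.
\]
As $f(r/\eps)-1=O(\eps^\vt)$ on the support of $\chi_\eps'$, we have $r^{1-n}|\Th_r(\cdot,0)|\le C\eps^{-n}\one_{\{r<2\eps\}}+C$. With \eqref{sys} this bounds $v_t(\cdot,0)$. The other claims are read off from \eqref{data}.
\end{proof}

Since $n+\vt\le\alpha$, Theorem~\ref{th:pw} and Lemma~\ref{l:reg} apply with constants independent of $\eps$. With $N_0$ from Lemma~\ref{l:reg}, put $r_0\defs\eps^{1/(4N_0)}$. We define the radius $\la(t)$ and the relative thickness $Q(t)$ of the shell by
\[
 w(\la(t),t)=\frac{M_0}2,\qquad Q\defs\frac1\la\int_0^{4\la}|r-\la|\dw=\frac1\la\int_0^\la w\dr+\frac1\la\int_\la^{4\la}\big(w(4\la)-w\big)\dr,
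\]
where $\mathrm dw=w_r\dr$. Both are continuous because $u>0$, and $|\la(0)-\eps|\le\eps^{1+\vt}$.

For $t_*<\tmax$, we call the solution \emph{trapped on $[0,t_*]$} if, for all $0\le t'\le t\le t_*$,
\begin{align}
 \big|\sqrt{\la(t)^2+a^2(t-t')}-\la(t')\big|&\le\delta\la(t'),\tag{T1}\label{T1}\\
 |\la(t)^{n-2}\F(t)-M_0^2F_*|&\le\delta,\tag{T2}\label{T2}\\
 |p(r,t)-M_0P_*(r/\la(t))|&\le\delta\quad\text{if }\tfrac{\la(t)}4\le r\le2r_0\text{ and }\big|\tfrac r{\la(t)}-1\big|\ge5\delta,\tag{T3}\label{T3}\\
 Q(t)&\le\la(t)^\gamma.\tag{T4}\label{T4}
\end{align}
By Lemma~\ref{l:data} this holds for $t_*=0$. For \eqref{T2} we use dominated convergence in the first term of \eqref{energy}. The other terms are $o(\eps^{2-n})$, by \eqref{vt} and
\begin{equation}\label{G}
 G(s)\le C+Cs(1+s)^{(k-1)_++\vt}.
\end{equation}
The following lemma, to be proved in Section~\ref{s:end}, is our main goal.

\begin{lemma}\label{l:trap}
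The solution is trapped on $[0,t_*]$ for every $t_*<\tmax$.
\end{lemma}

\section{Estimates away from the shell}\label{s:away}
In this section and the next, the solution is assumed to be trapped on $[0,t_*]$, and all times lie in this interval. We put
\[
 \La(t)\defs\sqrt{\la(t_*)^2+a^2(t_*-t)},\qquad M\defs w(4\la(t_*),t_*).
\]
Then $\La$ is smooth and decreasing, and \eqref{T1} gives $|\La/\la-1|\le\delta$, $\la\le2\eps$ and $t_*\le C\eps^2$. By \eqref{T4},
\begin{equation}\label{cheb}
 w((1-\eta)\la)+w(4\la)-w((1+\eta)\la)\le\la^\gamma/\eta\qquad\text{for }\eta\in(0,1).
\end{equation}
We first show that little mass arrives from outside.

\begin{lemma}\label{l:out}
For $r\ge3\la(t)$ we have $u\le Cr^{-n\kappa}$ and $|w-M|\le Cr$. In particular, $|M-M_0|\le C\eps$.
\end{lemma}
\begin{proof}
\emph{Step 1: boundary values.} Lemma~\ref{l:reg} gives $u\le A+Cr_0^{-N_0}\eps^{1/2}\le A+1$ for $r\ge r_0$. Next, let $t>0$ and $2\La(t)\le r\le\frac52\La(t)$. We apply Lemma~\ref{l:two} with $\rho=r$, $t_2=t$ and $t_1=(t-\La(t)^2/(10a^2))_+$. The interval $I$ in that lemma lies in $[\frac54\la(t'),3\la(t')]$ for $t'\in[t_1,t]$. By \eqref{cheb} and \eqref{T3} we may therefore take $\mu=C\La^\gamma$ and $P=C$. Using the first choice of $B$ if $t_1=0$ and the second otherwise, we get from \eqref{gamma} that
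\begin{equation}\label{edge}
 u(r,t)\le C\big(\La^{-n}+\La^{\gamma/k-\alpha}+\La^{-2n/(m+1)}\big)\le\La^{-\beta}.
\end{equation}

\emph{Step 2: a barrier.} Let
\[
 z\defs r^n-(2\La)^n,\qquad z_0\defs\La^{\beta+\gamma/4},\qquad\overline u\defs(\La^n/z)^N+z^{-\kappa}.
\]
Then $z_0=o(\La^n)$ and $(\La^n/z_0)^N=\La^{-\beta}$. We claim that $u<\overline u$ in $\{z>0,\ r\le2r_0\}$. This holds for $t=0$, and by Step~1 it holds where $z\le z_0$ or $r\ge r_0$. If the claim fails, there is thus a first time $t>0$ and a point $x$ with $z>z_0$ and $r=|x|<r_0$ at which $u=\overline u$. At this point,
\begin{equation}\label{ubar}
 1\le\overline u\le2\La^{-\beta},\qquad z\overline u\le\La^{\gamma/4}+z^{1-\kappa}\le Cr^{\gamma/4}.
\end{equation}

\emph{Step 3: estimate of $\Delta v(x,t)$.} Let $\varrho\defs(r-2\La(t))/(2+4a)$, which is comparable to $zr^{1-n}$ and at least $cr^{\beta+1}$. Let $\mathcal C\defs B_\varrho(x)\times((t-\varrho^2)_+,t]$. For $(y,t')\in\mathcal C$ we have $\La(t')\le\La(t)+a\varrho$, hence $|y|-2\La(t')\ge\frac12(r-2\La(t))$ and $u\le\overline u\le C\overline u(x,t)$. In $\mathcal C$ we write
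\[
 v(y,t')=\frac{M_0e^{-t'}}{2(n-2)}|y|^{2-n}+v^{(1)}+v^{(2)},
\]
where $v^{(1)}$ solves $(\partial_t-\Delta+1)v^{(1)}=u\one_{\mathcal C}$ in $\R^n$ with zero initial values. Then $|\nabla v^{(1)}|\le C\varrho\,\overline u(x,t)$. By Lemma~\ref{l:reg}, we may apply Lemma~\ref{l:log} with $s=0$ and $d=\min\{\varrho,cr^{2N_0}\}$, which gives $|\Delta v^{(1)}|\le C\overline u\,\ell(r)$ at $(x,t)$.

The function $e^{t'}v^{(2)}$ is caloric in $\mathcal C$, and $|\nabla v^{(2)}|\le C\delta r^{1-n}+C\varrho\,\overline u(x,t)$ by \eqref{T3}. If $\mathcal C$ reaches the initial time, then $D^2v^{(2)}=D^2\tilde v$ there. The interior gradient estimate, applied to $\nabla v^{(2)}$, thus gives $|\Delta v^{(2)}(x,t)|\le C\varrho^{-1}\sup_{\mathcal C}|\nabla v^{(2)}|+C$. With \eqref{ubar} we obtain
\[
 z|\Delta v(x,t)|\le C\delta+Cz\overline u\,\ell(r)\le C\delta+o(1).
\]

\emph{Step 4: contradiction.} Differentiation shows that
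\[
 n\kappa\le-\frac{z\overline u_r}{r^{n-1}\overline u}\le C,\qquad|\overline u_{rr}|\le C\frac{r^{2n-2}\overline u}{z^2},\qquad|\overline u_t|\le C\frac{\La^{n-2}\overline u}z.
\]
Moreover, $p\le-M_0/4$ by \eqref{T3}, and $s\psi'(s)\ge\min\{1,q\}\psi(s)$. We insert $u_r=\overline u_r$ and $u_{rr}\le\overline u_{rr}$ in $u_t=\Delta\Phi(u)-\psi'(u)u_rv_r-\psi(u)\Delta v$ and find
\[
 0\le\frac{z(u_t-\overline u_t)}{\psi(\overline u)}\le-c+z|\Delta v|+C\La^{n-2}\overline u^{1-q}+C\frac{r^{2n-2}\overline u^{k-1}}z.
\]
The third term is $o(1)$ by \eqref{ubar} and \eqref{range}. If $z\ge\La^n$, then $z\ge cr^n$, and the last term is at most $Cr^{n-2-n\kappa}=o(1)$. If $z<\La^n$, then $r\le3\La$ and $\overline u^{k-1}/z\le C\La^{-\beta(k-1)}/z_0$. For $k\ge1$ this follows from \eqref{ubar}, and for $k<1$ from $\overline u\ge(\La^n/z)^N$ and $N(1-k)\le1$. In that case the last term is at most $C\La^{\gamma/4}$. So $c\le C\delta+o(1)$, which is false. The claim and Step~1 give the bound for $u$.

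\emph{Step 5: the mass.} Integration yields $w(r,t)-w(3\la(t),t)\le Cr$. Fix $t$, and let $\xi$ be a smooth probability density supported in $(4\la(t),5\la(t))$ with $|\xi'|\le C\la(t)^{-2}$. On its support, $\Phi(u)+\psi(u)|p|\le C/\la(t)$ during $[t,t_*]$, by the choice of $\kappa$. Since $w_t=r^{n-1}\Phi(u)_r-\psi(u)p$, the derivative of $\int\xi w\dr$ is $O(1/\la(t))$ on this interval, whose length is at most $C\la(t)^2$. This proves $|w-M|\le Cr$. Taking $t=0$ gives the last statement.
\end{proof}

Next we separate the part of $p$ which is generated by cells outside the shell. We extend $w$ constantly to $r>R$ and use the operator $\T$ from \eqref{T} in dimension $n+2$ to define
\[
 g\defs r^{-n}\big(w-M\one_{\{r>\la\}}\big)\one_{\{|r/\La-1|>2\delta\}},\qquad p^\flat\defs r^n\T g,\qquad p^\sharp\defs p-p^\flat.
\]
By \eqref{sys} and \eqref{lift}, the function $e^tp^\sharp$ is annihilated by $\partial_t-L$ in $\{0<r<R,\ |r/\La-1|>2\delta\}$, and it equals $p$ at $t=0$.

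\begin{lemma}\label{l:in}
We have
\begin{alignat}{2}
 &|p^\flat|\le C_\delta r^n(r+\La)^{\gamma-n}\ell(r)&\qquad&\text{if }r\le R\text{ and }|r/\La-1|\ge3\delta,\label{flat}\\
 &w\le C\La^\gamma(r/\La)^n,\quad c(r/\La)^n\le p^\sharp\le C(r/\La)^n&&\text{if }r\le\La/2.\label{sharp}
\end{alignat}
\end{lemma}
\begin{proof}
Let $t_0\le t_*$ be maximal such that $w\le2^{n+3}\La^{\gamma-n}r^n$ for $r\le\La/2$ and $t\le t_0$. This inequality holds at $t=0$. We work on $[0,t_0]$. By \eqref{cheb} and Lemma~\ref{l:out}, $|g(r,t')|\le C_\delta(r+\La(t))^{\gamma-n}$ for all $r>0$ and $t'\le t$. At a point as in \eqref{flat}, the backward cylinder of radius $d=c_\delta r^{\alpha+2}$ avoids the jumps of $g$, and $|g_r|\le Cr^{-\alpha-2}$ in it by Theorem~\ref{th:pw}. So Lemma~\ref{l:log} gives \eqref{flat}.

With \eqref{T3} it follows that $c\le p^\sharp\le C$ for $r=\La/2$. Also $p^\sharp\to0$ as $r\to0$. In view of \eqref{init}, we may compare $e^tp^\sharp$ with multiples of the exact solution $f(r/\La)$. This gives the bounds for $p^\sharp$.

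Hence $p\ge(r/\La)^n(c-C_\delta\La^\gamma\ell(r))$ for $r\le\La/2$. The right-hand side is negative only if $r\le\exp(-c_\delta\La^{-\gamma})$, and therefore $v_r\ge-\La^{2n}$ for $r\le\La/2$. Let $\overline w\defs2^{n+2}\La^{\gamma-n}r^n-r^{n+1}$. Then $w\le\overline w$ for $t=0$, for $r=0$ and, by \eqref{cheb}, for $r=\La/2$. At a positive maximum of $w-\overline w$ we would have $u=r^{1-n}\overline w_r$, hence $\psi(u)/\phi(u)\le(1+u)^2\le\La^{-2n}$, and $u_r\le-(n+1)$. This gives $w_t=r^{n-1}J<0\le\overline w_t$, which is impossible. Thus $w\le\overline w$, and $t_0=t_*$ by continuity of $r^{-n}w$.
\end{proof}

\begin{lemma}\label{l:cons}
We have
\begin{gather}
 p\ge c(r/\la)^n\quad\text{if }\la^2\le r\le(1-5\delta)\la,\qquad|p|\le C(r/\la)^{n-1}\quad\text{if }r\le\La/2,\label{pin}\\
 u\le\la^{-\beta}\quad\text{if }r\notin(\la/4,4\la),\qquad\|u\|_{L^\infty(\Omega)}\le C\la^{-\alpha}\ell(\la)^{1/k},\label{usup}\\
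 v(R)+\|v\|^2+\langle G(u),1\rangle\le C\la^{2-n+\vt}.\label{lower}
\end{gather}
\end{lemma}
\begin{proof}
Lemma~\ref{l:in}, \eqref{T3} and $\ell(r)\le\ell(\la)+\ell(r/\la)$ give \eqref{pin}. For $r\le\la(t)/4$ we apply Lemma~\ref{l:two} on $[0,t]$ with $\mu=C\la(t)^{\gamma-n}r^n$ and $P=C(r/\la(t))^{n-1}$, which is allowed because $\La$ decreases. This yields $u\le C(\la^{-n}+\la^{\gamma/k-\alpha})\le\la^{-\beta}$. Lemma~\ref{l:out} and Theorem~\ref{th:pw} give the rest of \eqref{usup}. By Theorem~\ref{th:pw} and \eqref{pin}, $|v_r|\le C\ell(\la)(r+\la)^{1-n}$. As $\int_\Omega v\le C$, we get $v\le C\ell(\la)(r+\la)^{2-n}$ and $\|v\|^2\le C\la^{3-n}\ell(\la)^2$. The term involving $G$ is bounded by \eqref{G}, \eqref{usup} and \eqref{vt}.
\end{proof}

\begin{lemma}\label{l:far}
Let $\mu\in[0,M_0]$ and $\eta,B\ge0$. Suppose that $|e^tp+\mu|\le\eta+Br^{\gamma/2}$ on the curve $r=2\la(t)$ and on $[2\la(0),\frac R2]\times\{0\}$. Then $|e^tp+\mu|\le\eta+(B+C_\delta)r^{\gamma/2}$ for $2\la(t)\le r\le\frac R2$.
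\end{lemma}
\begin{proof}
In this region $|p^\flat|\le C_\delta r^{\gamma/2}$ by \eqref{flat}, and $|p(\frac R2,t)|\le C$ by Theorem~\ref{th:pw}. Since $Lr^{\gamma/2}<0$, the maximum principle for $\pm(e^tp^\sharp+\mu)$ gives the claim.
\end{proof}

\section{Relating $\D$ and the thickness of the shell}\label{s:thin}
If $0\le t-t'\le\delta\la(t)^2$, then $\la(t')/\la(t)=1+O(\delta)$ by \eqref{T1}. By \eqref{T2} and Lemma~\ref{l:data}, there is thus $K\ge1$, independent of $\delta$ and $\eps$, such that for all such $t,t'$,
\begin{equation}\label{K}
 \la(t)^{n-2}\int_{t'}^t\D\le K\delta\qquad\text{and}\qquad\la(0)^n\|v_t(\cdot,0)\|^2\le\frac K4.
\end{equation}
We call a time $t$ \emph{good} if $t=0$ or $\la(t)^n\D(t)\le4K$. At such times the shell is thin and the forces on it nearly balance.

\begin{lemma}\label{l:good}
At every good time,
\begin{gather}
 \int_0^Rr^{1-n}\Th_r^2\dr\le C\la^{-n},\qquad|\Th(r)-\Th(r')|\le C\Big|\frac{r-r'}\la\Big|^{1/2}\quad\text{for }r,r'\le5\la,\label{g1}\\
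 |\Th-M_0/2|\le C\sqrt\delta\quad\text{on }[(1-5\delta)\la,2r_0],\label{g2}\\
 Q\le C\la^\vt,\qquad|\Th(\la)-M/2|\le C\la^{\vt/2}.\label{g3}
\end{gather}
At every positive good time we also have
\begin{equation}\label{g4}
 \la^{2n-2}H(u)=\tfrac12w(M-w)+O(\la^{\vt/2})\quad\text{on }[\la/4,4\la].
\end{equation}
\end{lemma}
\begin{proof}
Estimate \eqref{g1} follows from \eqref{sys}, \eqref{lower} and the Cauchy--Schwarz inequality. Let $r_\pm\defs(1\pm5\delta)\la$. By \eqref{cheb} and Lemma~\ref{l:out}, $w(r_-)=o(1)$ and $w=M_0+o(1)$ on $[r_+,2r_0]$. So \eqref{T3} gives \eqref{g2} on this interval, and \eqref{g1} extends it to $[r_-,r_+]$. For $t=0$, \eqref{g3} follows from \eqref{init}.

Now let $t>0$ and $l\defs\la^{1+\vt}$. By the definition of $J$,
\[
 H(u)_r=r^{2-2n}p\,w_r+\frac{uJ}{\psi(u)}.
\]
Here \eqref{usup} and \eqref{vt} show that
\[
 \la^{2n-2}\int_l^R\frac{u|J|}{\psi(u)}\dr\le\la^{2n-2}\D^{1/2}\Big(\int_l^Rr^{2-2n}(1+u)^{1-q}\dw\Big)^{1/2}\le C\la^\vt.
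\]
As the mass is bounded, there are points
\[
 r_1\in(l,2l),\quad r_2\in(\la-2l,\la-l),\quad r_3\in(\la+l,\la+2l),\quad r_4\in(4\la,5\la)
\]
at which $u\le Cl^{-n}$, and hence $\la^{2n-2}H(u)\le C\la^\vt$ by \eqref{vt}. With $\tilde p\defs(\la/r)^{2n-2}p$ we conclude that
\begin{equation}\label{bal}
 \la^{2n-2}H(u(r))=\int_{r_i}^r\tilde p\dw+O(\la^\vt)\quad\text{for }r\ge l,\qquad\int_{r_i}^{r_{i'}}\tilde p\dw=O(\la^\vt)
\end{equation}
for all $i,i'\in\{1,2,3,4\}$.

On $(r_1,r_-)$ we have $\tilde p\ge c$ by \eqref{pin}. On $(r_-,r_2)$ we have $\tilde p\ge\frac{M_0}2-w-C\sqrt\delta$ by \eqref{g2}. The mean value of $w$ on the latter interval with respect to $\mathrm dw$ is $\frac12(w(r_-)+w(r_2))\le\frac{M_0}4+o(1)$. Therefore $\int_{r_1}^{r_2}\tilde p\dw\ge c(w(r_2)-w(r_1))$. Since $w(r_1)\le C\la^\vt$ by \eqref{sharp}, we obtain $w(r_2)\le C\la^\vt$.

Similarly, $-\tilde p\ge c$ on $(r_+,r_4)$ by \eqref{T3}, and $-\tilde p\ge w-\frac{M_0}2-C\sqrt\delta$ on $(r_3,r_+)$, where the mean value of $w$ is at least $\frac34M_0-o(1)$. So $w(r_4)-w(r_3)\le C\la^\vt$, and $w(r_3)=M+O(\la^\vt)$ by Lemma~\ref{l:out}. These bounds give $Q\le C\la^\vt$.

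On $(r_2,r_3)$, \eqref{g1} yields $\tilde p=\Th(\la)-w+O(\la^{\vt/2})$. Thus \eqref{bal} gives $M\Th(\la)-M^2/2=O(\la^{\vt/2})$, which completes \eqref{g3}. Finally, \eqref{g4} follows from the first identity in \eqref{bal} with $i=2$, because $\tilde p$ is bounded on $[\la/4,4\la]$.
\end{proof}

In the next lemma it is essential that $D_1h$ has coefficient $1$.

\begin{lemma}\label{l:en}
Let $t_1$ be good and $t_2\ge t_1$. Write $\la\defs\la(t_2)$ and $\eta\defs\la^{\vt/2}$, and assume that $h\defs(t_2-t_1)/\la^2\le\delta$. Indicating evaluation at $t_i$ by the index $i$, put
\begin{gather*}
 X\defs Q_2+\la^{n-2}\int_0^Rr^{1-n}(\Th_2-\Th_1)^2\dr,\qquad Y\defs\la^{n-2}\int_{t_1}^{t_2}\D,\\
 Z\defs|\la_1/\la_2-1|,\qquad D_1\defs\la^n\|v_t(\cdot,t_1)\|^2.
\end{gather*}
Then, with a constant $C_1$ independent of $\delta$ and $\eps$,
\[
 Y\le D_1h+C_1h^{9/8}+C_1\eta,\qquad X\le C(h+\eta),\qquad Z\le C(h+\eta)^{3/4}.
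\]
\end{lemma}
\begin{proof}
We may assume $h>0$. We note that $D_1\le C$, $Z\le C\delta$ and $\|v_2-v_1\|^2\le\la^{4-n}hY$.

\emph{Step 1: expansion of the energy.} Integration by parts and conservation of mass give
\begin{align*}
 \F_2-\F_1&=-\langle v_t(\cdot,t_1),v_2-v_1\rangle+\tfrac12\|v_2-v_1\|^2+\langle G(u_2)-G(u_1),1\rangle\\
 &\quad+\int_0^Rr^{1-n}\Big(\tfrac12(p_2-p_1)^2+(w_2-w_1)p_2\Big)\dr.
\end{align*}
With $\theta\defs\Th_1-\frac M2$, the last bracket equals
\[
 \tfrac12(\Th_2-\Th_1)^2+e_2-e_1+M\theta\,\big(\one_{\{r>\la_2\}}-\one_{\{r>\la_1\}}\big),
\]
where
\[
 e_i\defs\tfrac12w_i(M-w_i)+\theta\,\big(w_i-M\one_{\{r>\la_i\}}\big)=
 \begin{cases}w_i(\Th_1-w_i/2),&r<\la_i,\\(M-w_i)(w_i/2-\theta),&r>\la_i.\end{cases}
\]
By \eqref{g1} and \eqref{g3}, $|\theta|\le C(\eta+Z^{1/2})$ between $\la_1$ and $\la_2$. Writing $E_i\defs\la^{n-2}\int_0^Rr^{1-n}e_i\dr$ and using \eqref{lower} and $G\ge0$, we get
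\begin{equation}\label{e1}
 Y+\tfrac12(X-Q_2)+E_2\le\sqrt{D_1hY}+E_1+C\eta+CZ^{3/2}.
\end{equation}

\emph{Step 2: $E_1\le C\eta$ and $E_2\ge cQ_2-C\eta$.} For $r\ge4\la_i$, Lemma~\ref{l:out} and Theorem~\ref{th:pw} give $|e_i|\le Cr\ell(r)$. For $r\le\la_1^2$, \eqref{sharp} and \eqref{pin} give $|e_i|\le C(r/\la)^n$. These two regions contribute $O(\la\ell(\la)^2)=O(\eta)$ to $E_i$. By \eqref{sharp}, \eqref{pin} and \eqref{g1}, $|\Th_1|\le C(r/\la)^{n-1}$ for $r\le5\la_1$. Hence $E_1\le C(Q_1+\eta)\le C\eta$.

Let $\tilde r\defs(1-5\delta)\min\{\la_1,\la_2\}$. On $(\la_1^2,\tilde r)$ we have $\Th_1\ge p_1\ge c(r/\la)^n$, while $w_2\le C_\delta\la^\gamma(r/\la)^n$ by \eqref{sharp} and \eqref{cheb}. On $(\tilde r,4\la)$ we have $|\theta|\le C\sqrt\delta$ by \eqref{g1} and \eqref{g2}. Since $w_2(\la)=M_0/2$, it follows that
\[
 \Th_1-w_2/2\ge c(r/\la)^n\quad\text{on }(\la_1^2,\la),\qquad c\le w_2/2-\theta\le C\quad\text{on }(\la,4\la).
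\]
Using $M=w_2(4\la)+O(\la)$, we arrive at
\[
 E_2\ge\frac c{\la^2}\int_0^\la rw_2\dr+\frac c\la\int_\la^{4\la}\big(w_2(4\la)-w_2\big)\dr-C\eta\ge cQ_2-C\eta,
\]
because $\int_0^\la rw_2\dr\ge\frac\la2\int_0^\la w_2\dr$ for the increasing function $w_2$. As $2\sqrt{D_1hY}\le D_1h+Y$, inequality \eqref{e1} becomes
\begin{equation}\label{e2}
 Y+cX\le D_1h+C\eta+CZ^{3/2}.
\end{equation}

\emph{Step 3: displacement of the shell.} Let $\xi$ equal $1$ between $\la_1$ and $\la_2$ and decay linearly to $0$ within distance $\la\sqrt h$ on either side. Then
\[
 \la^{n-2}\Big|\int_0^Rr^{1-n}\xi(p_2-p_1)\dr\Big|=\la^{n-2}\Big|\int_0^R\xi'(v_2-v_1)\dr\Big|\le Ch^{1/4}Y^{1/2}.
\]
We insert $p_i=\Th_i-w_i$ and use $\int\xi\,|w_i-M\one_{\{r>\la_i\}}|\dr\le C\la(Q_i+\la)$. This gives
\[
 cZ\le C(Z+\sqrt h)^{1/2}X^{1/2}+C(X+\eta)+Ch^{1/4}Y^{1/2},
\]
and by Young's inequality,
\begin{equation}\label{e3}
 Z\le C(X+\eta)+Ch^{1/4}(X+Y)^{1/2}.
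\end{equation}
Since $Z\le C\delta$, this implies $Z^{3/2}\le C\sqrt\delta(X+\eta)+Ch^{3/8}(X+Y)^{3/4}$. For small $\delta$, \eqref{e2} therefore yields
\[
 Y+cX\le D_1h+C\eta+Ch^{3/8}(X+Y)^{3/4}.
\]
Young's inequality first gives $X+Y\le C(h+\eta)$. Inserting this on the right-hand side and in \eqref{e3} proves the remaining claims.
\end{proof}

\begin{lemma}\label{l:hole}
For every $t$ there is a good time $\hat t\in[t-C\la(t)^{2+\vt/2},t]$. Moreover, $Q(t)\le C\la(t)^{\vt/2}$.
\end{lemma}
\begin{proof}
We may assume $t>0$. Let $\la=\la(t)$, $\eta=\la^{\vt/2}$ and $h_0\defs\min\{\delta,t/\la^2\}$. For $h\in(0,h_0]$ put
\[
 Y(h)\defs\la^{n-2}\int_{t-h\la^2}^t\D,\qquad B(h)\defs\frac{Y(h)-C_1\eta}h.
\]
Then $B(h_0)\le K$. This follows from \eqref{K}, directly if $h_0=\delta$ and through Lemma~\ref{l:en} with $t_1=0$ otherwise.

If $Y'(h)=\la^n\D(t-h\la^2)\le3K$, then $t-h\la^2$ is good, and Lemma~\ref{l:en} gives $B(h)\le Y'(h)+C_1h^{1/8}$. The same inequality is trivial if $Y'(h)>3K$ and $B(h)\le2K$. So wherever $B\le2K$,
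\[
 B'=\frac{Y'-B}h\ge-C_1h^{-7/8}.
\]
Integrating downwards from $h_0$, we see that $B\le K+8C_1\delta^{1/8}<2K$ on $(0,h_0]$.

Let $h_1\defs C_1\eta/K\le\delta$. If $h_1>h_0$, we take $\hat t=0$. Otherwise $Y(h_1)\le3Kh_1$, so that $Y'(h)\le3K$ for some $h<h_1$, and we take $\hat t=t-h\la^2$. The bound for $Q(t)$ follows from Lemma~\ref{l:en} with $t_1=\hat t$.
\end{proof}

\section{Conclusion: collapse in finite time}\label{s:end}
We now fix $\delta$ as required by the preceding sections. Consider a sequence of solutions as in Section~\ref{s:data}, the $j$-th of which is trapped on $[0,t_j]$, in one of two situations:
\begin{itemize}
\item[(A)] $\eps=\eps_j\to0$;
\item[(B)] the solution does not depend on $j$, the times $t_j$ increase, and $\la(t_j)\to0$.
\end{itemize}
We take $t_*=t_j$. In both cases $\la_j\defs\la(t_j)\to0$. By Lemma~\ref{l:out}, the corresponding numbers $M$ converge to some $M_\infty>0$, and $M_\infty=M_0$ in case (A).

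\begin{lemma}\label{l:comp}
As $j\to\infty$,
\begin{gather}
 \la_j^{-2}\big(\la(t)^2-\la_j^2-a^2(t_j-t)\big)\to0\quad\text{uniformly for }t\in[(t_j-\la_j^2)_+,t_j],\label{c1}\\
 \la_j^{n-2}\F(t_j)\to M_\infty^2F_*,\label{c2}\\
 p(\la_jy,t_j)\to M_\infty P_*(y)\quad\text{uniformly for }y\in[\tfrac14,2]\text{ with }|y-1|\ge5\delta.\label{c3}
\end{gather}
\end{lemma}
\begin{proof}
In this proof, $o(1)$ refers to $j\to\infty$. For $t<0$ we set $\la(t)\defs\sqrt{\la(0)^2-a^2t}$, $w\defs M_0\one_{\{r>\la\}}$, $\Th\defs M_0\Th_*(r/\la)$ and $p\defs\Th-w$, so that $p_t=L\Th$ there. We pass to the variables $y=r/\la_j$ and $s=(t-t_j)/\la_j^2\le0$, and write $\la^j(s)\defs\la(t)/\la_j$, $\Th^j(y,s)\defs\Th(r,t)$, and likewise $w^j$ and $p^j$. In case (A), the jumps of these functions at $t=0$ tend to zero in $L^2_{\rm loc}([0,\infty))$ by \eqref{init}. In case (B), the time $t=0$ corresponds to $s\to-\infty$.

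Fix $S>0$ and let $s\in[-S,0]$. By \eqref{T1}, $\la^j$ is bounded above and below. For $t>0$, Lemmas~\ref{l:en} and \ref{l:hole} show that $\Th^j(\cdot,s)$ differs by $o(1)$ in $L^2(0,S)$ from its value at the good time $\hat t$. The latter is bounded in $H^1(0,S)$ by \eqref{g1}. The same lemmas give, for $0\le s-s'\le\frac\delta2\la^j(s)^2$,
\begin{align*}
 |\la^j(s)-\la^j(s')|&\le C\la^j(s)^{-1/2}(s-s')^{3/4}+o(1),\\
 \|\Th^j(\cdot,s)-\Th^j(\cdot,s')\|_{L^2(0,S)}&\le C(S)(s-s')^{1/2}+o(1).
\end{align*}
For the extension to $t<0$ these bounds are explicit. By the Arzel\`a--Ascoli argument, a subsequence satisfies $\la^j\to\la^\infty$ and $\Th^j\to\Th^\infty$ in $L^2_{\rm loc}([0,\infty))$, both locally uniformly in $s\le0$. The limit $\la^\infty$ satisfies \eqref{holder}. The limit $\Th^\infty$ is locally bounded in $H^1$ and continuous in $L^2$, hence jointly continuous.

For fixed $s$, the values at the good times converge locally uniformly in $y$. As $r_0/\la_j\to\infty$, \eqref{g1}--\eqref{g3} show that $\Th^\infty$ is bounded, vanishes at $y=0$ and equals $M_\infty/2$ at $y=\la^\infty$. By \eqref{cheb} and Lemma~\ref{l:out}, $w^j\to M_\infty\one_{\{y>\la^\infty\}}$ in the same sense as $\Th^j$. For $t>0$ we have $p^j_s=L\Th^j-\la_j^2p^j$, so the limit solves \eqref{stefan}. Lemma~\ref{l:liou} now gives $\la^\infty=\sqrt{1-a^2s}$ and $\Th^\infty=M_\infty\Th_*(y/\la^\infty)$. In particular, the whole sequence converges, and \eqref{c1} holds.

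By \eqref{energy} and \eqref{lower},
\[
 \la_j^{n-2}\F(t_j)=\frac12\int_0^{R/\la_j}y^{1-n}\big(\Th^j(y,0)^2-w^j(y,0)^2\big)\,\mathrm dy+o(1).
\]
The integrand is bounded for $y\le\frac14$ by \eqref{sharp} and \eqref{pin}, and it is $O(y^{1-n})$ for $2\le y\le2r_0/\la_j$ by \eqref{T3}. By Theorem~\ref{th:pw}, larger $y$ contribute $O((\la_j/r_0)^{n-2}\ell(r_0)^2)=o(1)$. This proves \eqref{c2}.

Finally, consider the region where $s\ge-1$, $t\ge0$, $\frac18\le y\le3$ and $|r/\La-1|\ge3\delta$, and note that $\La=\la_j\la^\infty$. There $p^\flat\to0$ uniformly by \eqref{flat}. The function $e^{t-t_j}p^\sharp-M_\infty P_*(r/\La)$ is annihilated by $\partial_t-L$ and tends to zero in $L^2(\mathrm dy\,\mathrm ds)$. If the region meets $t=0$, its values there tend to zero uniformly, by \eqref{init} and \eqref{c1}. The local $L^2$--$L^\infty$ estimate for parabolic equations gives \eqref{c3}.
\end{proof}

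\begin{proof}[Proof of Lemma~\ref{l:trap}]
The solution is trapped for $t_*=0$, and \eqref{T1}--\eqref{T4} are closed conditions. By continuity it suffices to show that, for small $\eps$, a trapped solution satisfies them with halved right-hand sides.

For \eqref{T4} this follows from Lemma~\ref{l:hole}, since $\gamma<\vt/2$. Case (A) of Lemma~\ref{l:comp} allows arbitrary data $(\tilde u,\tilde v)$ and arbitrary times up to which the solution is trapped. Hence the errors in \eqref{c1}--\eqref{c3} are $o(1)$, uniformly over all these choices. This improves \eqref{T2}, and it improves \eqref{T3} for $r\le2\la$. For $2\la\le r\le2r_0$ we then use Lemma~\ref{l:far} with $\mu=M_0/2$, $\eta=o(1)$ and $B=C$.

Given $t'<t$, put $\tau_0\defs t$ and $\tau_{i+1}\defs\max\{t',\tau_i-\la(\tau_i)^2\}$, stopping when $t'$ is reached. Summing \eqref{c1} over these steps gives
\begin{equation}\label{sum}
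 |\la(t')^2-\la(t)^2-a^2(t-t')|\le o(1)\sum_i\la(\tau_i)^2\le o(1)\big(t-t'+\la(t')^2\big)\le o(1)\la(t')^2,
\end{equation}
where we used \eqref{T1}. This improves \eqref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{l:trap} and \eqref{T1}, $T\defs\tmax\le C\eps^2$, so $u$ is unbounded. Thus \eqref{usup} forces $\liminf_{t\nearrow T}\la(t)=0$, and then $\la(t)\to0$ by \eqref{T1}. Case (B) of Lemma~\ref{l:comp} therefore applies to every sequence $t_j\nearrow T$. By Lemma~\ref{l:out}, $w(4\la(t),t)$ has a limit $M_*$ with $|M_*-M_0|\le C\eps$, and
\begin{equation}\label{final}
 u\le Cr^{-\sigma}\quad\text{and}\quad|w-M_*|\le Cr\qquad\text{for }r\ge3\la(t).
\end{equation}
Estimate \eqref{sum} now holds with $o(1)$ referring to $t'\nearrow T$. Letting $t\nearrow T$ in it shows that $\la(t')/\sqrt{T-t'}\to a$.

By Lemma~\ref{l:reg}, $u$ and $v$ converge locally uniformly in $\Ombar\setminus\{0\}$ as $t\nearrow T$. So (i) follows from \eqref{final}, and (ii) follows from \eqref{final} and \eqref{cheb}.

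By \eqref{c3}, $p(2\la(t),t)\to-M_*/2$. For each $\eta>0$, Lemma~\ref{l:far} thus applies for all $t_*<T$ with $\mu=e^TM_*/2$ and some $B$ independent of $t_*$. Hence $p(r,t)\to-M_*/2$ as $(r,t)\to(0,T)$ with $r\ge2\la(t)$. Integrating $v_r=r^{1-n}p$ gives (iii).

The upper bound in (iv) is \eqref{usup}. For large $j$, let $t_j$ be the good time that Lemma~\ref{l:hole} assigns to $T-\frac1j$. Then $j(T-t_j)\to1$. By \eqref{g4} and the first part of \eqref{usup},
\[
 \la(t_j)^{2n-2}H\big(\|u(\cdot,t_j)\|_{L^\infty(\Omega)}\big)\to\frac{M_*^2}8,
\]
and the maximum of $u(\cdot,t_j)$ is attained in $[\la(t_j)/4,4\la(t_j)]$. As $H(s)/s^k\to1/k$ for $s\to\infty$, this proves the rest of (iv).
\end{proof}

\appendix
\section{Pointwise upper estimates}\label{s:pw}
Throughout this appendix, $n\ge2$, $-1<m-q<\frac{n-2}n$, and $(u,v)$ solves \eqref{KS} with admissible data.

\subsection{A logarithmic estimate for heat potentials}
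Let $\Gamma_h$ be the heat kernel of $\R^{n'}$. For bounded measurable $g$ we put
\begin{equation}\label{T}
 \T g(\cdot,t)\defs\int_0^te^{-h}\,\Delta\Gamma_h*g(\cdot,t-h)\,\mathrm dh.
\end{equation}
On relatively open subsets of $\{t\ge0\}$ where $g$ is locally uniformly H\"older continuous in space, $\T g$ is continuous, vanishes at $t=0$ and solves $(\partial_t-\Delta+1)\T g=\Delta g$ in the sense of distributions. If $n'=n+2$ and $g$ is radial, then $r^n\Delta g=L(r^ng)$, and so on such sets
\begin{equation}\label{lift}
 (\partial_t-L+1)(r^n\T g)=L(r^ng).
\end{equation}

\begin{lemma}\label{l:log}
Let $0\le s<n'$, $\la\ge0$, $B,t>0$, $d\in(0,1]$ and $x\in\R^{n'}\setminus\{0\}$. Suppose that $|g(y,\tau)|\le B(|y|+\la)^{-s}$ on $\R^{n'}\times(0,t)$ and that
\[
 |g(y,\tau)-g(x,\tau)|\le B(|x|+\la)^{-s}\big(|y-x|/d\big)^{1/2}\qquad\text{for }|y-x|<d,\ (t-d^2)_+<\tau<t.
\]
Then $|\T g(x,t)|\le C(n',s)B(|x|+\la)^{-s}\ell(d)$.
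\end{lemma}
\begin{proof}
Splitting the integral at $|y|=|x|/2$ shows that $(\Gamma_{2h}*|\cdot|^{-s})(x)\le C|x|^{-s}$. Hence $(\Gamma_{2h}*(|\cdot|+\la)^{-s})(x)\le C(|x|+\la)^{-s}$. As $|\Delta\Gamma_h|\le Ch^{-1}\Gamma_{2h}$, the part $h\ge d^2$ of \eqref{T} obeys the claimed bound. For $h<d^2$ we subtract $g(x,t-h)$, which is allowed because $\int\Delta\Gamma_h=0$. For all $y$, the difference is at most $B((|x|+\la)^{-s}+(|y|+\la)^{-s})(|y-x|/d)^{1/2}$. Since $|y|^{1/2}|\Delta\Gamma_h(y)|\le Ch^{-3/4}\Gamma_{2h}(y)$, this part is at most $CB(|x|+\la)^{-s}$.
\end{proof}

\subsection{A local estimate for $u$}
The exponent $\alpha$ reflects that the problem is one-dimensional away from the origin. We exploit this by Kruzhkov's doubling of variables \cite{Kr}, localized as in \cite{IL}.

\begin{lemma}\label{l:two}
Let $\rho\in(0,R)$, $I\defs\{r\le R:|r^n-\rho^n|\le\rho^n/2\}$, $0\le t_1<t_2<\tmax$ and $\mu,P>0$. Suppose that $\operatorname{osc}_Iw(\cdot,t)\le\mu$ and $\sup_I|p(\cdot,t)|\le P$ for $t\in[t_1,t_2]$. Then
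\[
 u(\rho,t_2)\le C(n,m,q)\big(1+\mu\rho^{-n}+(\mu P\rho^{2-2n})^{1/k}+B\big).
\]
Here one may take $B=\sup_Iu(\cdot,t_1)$ or, if $m>-1$, $B=\big(\mu^2\rho^{2-2n}/(t_2-t_1)\big)^{1/(m+1)}$.
\end{lemma}
\begin{proof}
Let $U$ be the right-hand side, with a large constant $C$. In the variable $s=r^n/n$ we have $w_s=u$ and $w_t=r^{2n-2}\phi(u)w_{ss}-\psi(u)p$. Put $s_0\defs\rho^n/n$ and $\omega(\xi)\defs U\xi-U^2\xi^2/(8\mu)$. Then $\omega'\in[U/2,U]$ on $[0,2\mu/U]$, and $\omega(2\mu/U)>\mu$. Let $\tau(t)\defs0$ for the first choice of $B$ and $\tau(t)\defs\mu(t_2-t)/(t_2-t_1)$ for the second. Consider
\[
 \Psi(s,s',t)\defs w(s',t)-w(s,t)-\omega(s'-s)-16\mu(s/s_0-1)^2-\tau(t)
\]
on the set where $|s/s_0-1|\le\frac14$, $0\le s'-s\le2\mu/U$, $s'\le R^n/n$ and $t\in[t_1,t_2]$. As $U\ge32\mu/s_0$, both $s$ and $s'$ correspond to points of $I$. We have $\Psi\le0$ if $t=t_1$, if $|s/s_0-1|=\frac14$, or if $s'-s\in\{0,2\mu/U\}$.

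At a positive maximum, $\Psi_s=0$ and $\Psi_{ss}\le0$ would therefore give $u(s,t)\in[U/4,2U]$ and $w_{ss}(s,t)\ge U^2/(8\mu)$. Since $\psi/\phi\le CU^{2-k}$ on $[U/4,2U]$, the choice of $U$ then yields
\[
 w_t(s,t)\ge\phi(u)\big(c\rho^{2n-2}U^2/\mu-CPU^{2-k}\big)\ge c\rho^{2n-2}U^{m+1}/\mu>-\tau'.
\]
If $s'=R^n/n$, then $w_t(s',t)=0$. Otherwise $u(s',t)\in[U/2,U]$ and $w_{ss}(s',t)\le-U^2/(4\mu)$, so that $w_t(s',t)\le0$ in the same way. Hence $\Psi_t<0$, a contradiction. Thus $\Psi\le0$, and we conclude by taking $s=s_0$, $t=t_2$ and $s'\searrow s_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:pw}}
\begin{proof}[Proof of Theorem~\ref{th:pw}]
Fix $T'<\tmax$ and let $S\defs e+\sup_{t\le T'}\|r^{\alpha+1}u(\cdot,t)\|_{L^\infty(\Omega)}<\infty$. Extend $w$ constantly to $r>R$ and regard $g\defs r^{-n}w$ as a function on $\R^{n+2}$. It is Lipschitz continuous in space, $|g|\le Cr^{-n}$, and $|g_r|\le CSr^{-\alpha-2}$ for $r\le2R$. Lemma~\ref{l:log} with $s=n$, $\la=0$ and $d=cr^{\alpha+2}/S$ gives $|r^n\T g|\le C\ell(r)\ln S$ for $r\le R$.

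By \eqref{sys} and \eqref{lift}, $p-r^n\T g$ is annihilated by $\partial_t-L+1$. It vanishes at $r=0$, and it is bounded by $A$ at $t=0$ and by $C\ln S$ at $r=R$. The maximum principle thus shows that $|p|\le C\ell(r)\ln S$. Since $\alpha>n$, Lemma~\ref{l:two} with $t_1=0$ and $\mu=C$ now yields
\[
 u\le Cr^{-\alpha}\big(\ell(r)\ln S\big)^{1/k}\qquad\text{for }t\le T'.
\]
So $S\le C(\ln S)^{1/k}$, which bounds $S$ independently of $T'$.
\end{proof}

Finally, we record a crude H\"older estimate.

\begin{lemma}\label{l:reg}
In the situation of Theorem~\ref{th:pw}, assume also that $\int_\Omega v_0\le A$ and $|u_{0r}|\le Ar^{-n-2}$. Then there are $C,N_0\ge1$, depending only on $n,R,m,q,A$, such that
\[
 |u(r,t)-u(r',t')|+|v(r,t)-v(r',t')|\le Cr^{-N_0}\big(|r-r'|^{1/2}+|t-t'|^{1/4}\big)
\]
for $0<r\le r'\le R$ and $0\le t,t'<T'\defs\min\{1,\tmax\}$.
\end{lemma}
\begin{proof}
By Theorem~\ref{th:pw} and the $L^1$ bound for $v$, each of $u$, $v$, $|\nabla v|$, $\phi(u)^{\pm1}$, $\psi(u)$ and $|\psi'(u)|$ is bounded by a multiple of a negative power of $r$. We test the equations in \eqref{KS} with $r^{N_1}u$ and $r^{N_1}v_t$, respectively, where $N_1$ is large. By Young's inequality, this gives
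\[
 \int_0^{T'}\!\!\int_\Omega r^{N_2}\big(|\nabla u|^2+v_t^2+|\Delta v|^2\big)\le C
\]
for some $N_2$. Testing the first equation with $r^{N_3}\Phi(u)_t$, where $N_3$ is larger still, we obtain
\[
 \int_\Omega r^{N_3}\phi(u)u_t^2+\frac{\mathrm d}{\mathrm dt}\int_\Omega r^{N_3}|\nabla\Phi(u)|^2\le C\int_\Omega r^{N_2}\big(|\nabla u|^2+|\Delta v|^2\big).
\]
Hence the norms of $u$ and $v$ in $L^\infty(0,T';H^1(\frac r2,R))\cap H^1(0,T';L^2(\frac r2,R))$ are at most $Cr^{-N_0}$. The claim follows from the one-dimensional inequalities $[\varphi]_{C^{1/2}}\le\|\varphi'\|_{L^2}$ and $\|\varphi\|_{L^\infty}^2\le C\|\varphi\|_{L^2}\|\varphi\|_{H^1}$.
\end{proof}

\end{document}
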